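\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{THEOREM}[section]
\newtheorem{cor}[thm]{COROLLARY}
\newtheorem{defn}[thm]{DEFINITION}
\newtheorem{ex}[thm]{EXAMPLE}
\newtheorem{lemma}[thm]{LEMMA}
\newtheorem{prob}[thm]{PROBLEM}
\newtheorem{prop}[thm]{PROPOSITION}

\newcommand{\mN}{{\mathbb N}}
\newcommand{\mZ}{{\mathbb Z}}
\newcommand{\mR}{{\mathbb R}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\Sub}{{\rm Sub}}
\newcommand{\St}{{\rm St}}
\newcommand{\Mov}{{\rm Mov}}
\newcommand{\Bad}{{\rm Bad}}
\newcommand{\e}{{\epsilon}}

\begin{document}

\title{Stabilizers and topological models of non-free group actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider an ergodic action of a countable group $G$, with no assumption of freeness, and the distribution $\nu$ of its stabilizers. We prove that the action has a minimal model if and only if the support of $\nu$ contains exactly one uniformly recurrent subgroup $Z$, and every subgroup in the support contains a member of $Z$. For measure-preserving actions of amenable groups, we prove that there is a strictly ergodic model if and only if $\nu$ stochastically dominates all invariant random subgroups concentrated on its support. Thus we determine exactly how far the minimal model theorem of Weiss and the Jewett--Krieger theorem for amenable groups extend beyond free actions. The second result rests on a minimax theorem for zero-dimensional actions with arbitrary stabilizers, which replaces the Rokhlin lemma. As applications, we describe the ergodic invariant random subgroups of minimal actions, characterize allosteric groups, and show that every countable acylindrically hyperbolic group is allosteric.
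\end{abstract}


\maketitle

\section{Introduction}\label{sec-intro}

Let $G$ be a countable group acting by Borel automorphisms on a standard probability space $(Y,m)$. We write $(Y,G,m)$ for the action, and we always assume that it is \emph{nonsingular}, that is, $G$ preserves the null sets of $m$. A \emph{compact $G$-space} is a compact metrizable space on which $G$ acts by homeomorphisms. Such a space $X$, with a Borel probability measure $\mu$, is a \emph{model} of $(Y,G,m)$ if there is an equivariant Borel bijection between invariant conull subsets of $Y$ and $X$ which carries $m$ to $\mu$. The model is \emph{minimal} if all orbits in $X$ are dense, \emph{uniquely ergodic} if $\mu$ is the one and only invariant probability measure on $X$, and \emph{strictly ergodic} if it has both properties.

For free actions these properties place no restriction on the measurable dynamics. Jewett \cite{Jewett} and Krieger \cite{Krieger} proved that every ergodic measure-preserving action of $\mZ$ has a strictly ergodic model. Weiss and Rosenthal extended this to free actions of amenable groups; see \cite{Weiss1985}, and \cite{FH,Weiss2025} for a complete proof. Weiss \cite{Weiss2012} found minimal models for free ergodic measure-preserving actions of all countable groups, and Hartman and Zimhoni \cite{HZ} recently treated free nonsingular actions.

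Freeness cannot be dropped from these theorems. Glasner and Weiss \cite{GW} found an ergodic action of the lamplighter group which has no minimal model. This leaves the following problem.

\begin{prob}\label{prob-main}
Determine which ergodic actions have a minimal model, and which have a strictly ergodic model. In particular, determine how the stabilizers of a minimal, or strictly ergodic, action can be distributed.
\end{prob}

The second part of the problem is at the root of a line of work which compares the stabilizers of topologically generic points with those of almost every point. Bergeron and Gaboriau \cite{BG} and Ab\'ert and Elek \cite{AE} showed that the two may differ, even for minimal equicontinuous Cantor actions. Gr\"oger and Lukina \cite{GL} gave a sufficient condition for them to agree for such actions, and asked for a description of the distribution of stabilizers when they do not. Joseph \cite{Joseph1} asked for which groups the former can be trivial while the latter are not.

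We solve Problem \ref{prob-main} for minimal models of actions of all countable groups, and for strictly ergodic models of actions of all countable amenable groups. In both cases the answer depends only on the distribution of stabilizers.

\medskip
Let $\Sub(G) \subset \{0,1\}^G$ be the compact space of subgroups of $G$, with the action by conjugation. An \emph{invariant random subgroup}, or IRS, is an invariant Borel probability measure on $\Sub(G)$ \cite{AGV}. A \emph{uniformly recurrent subgroup}, or URS, is a minimal non-empty closed invariant subset of $\Sub(G)$ \cite{GW}. If $X$ is a minimal compact $G$-space, then the closure of the set of its stabilizers contains exactly one URS, called the \emph{stabilizer URS} of $X$ \cite[Proposition 1.2]{GW}.

For an action $(Y,G,m)$, let $\St(y) = G_y = \{g \in G \mid gy = y\}$, and put
\begin{align}\label{eq-nu} \nu = \St_* m, \qquad \Sigma = {\rm supp}(\nu) \subset \Sub(G). \end{align}
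If $m$ is invariant, then $\nu$ is an IRS. For a finite set $F \subset G$, let
$$\Mov(F) = \{y \in Y \mid fy \ne y \textrm{ for all } f \in F\}.$$
A Borel subset of $Y$ is \emph{syndetic} if finitely many of its translates cover a conull set.

\begin{thm}\label{thm-minimal}
Let $G$ be a countable group, and let $(Y,G,m)$ be an ergodic nonsingular action. The following are equivalent.
\begin{enumerate}
\item The action has a minimal model.
\item The set $\Sigma$ contains exactly one URS $Z$, and every $H \in \Sigma$ contains a subgroup which belongs to $Z$.
\item For every finite $F \subset G$, the set $\Mov(F)$ is null or syndetic.
\end{enumerate}
In this case $Z$ is the stabilizer URS of every minimal model. The model can be chosen zero-dimensional, and it is then a Cantor set if $m$ is non-atomic.
\end{thm}

The uniqueness of the URS in (2) is the obstruction found in \cite{GW}. By itself it is not sufficient, see Example \ref{ex-lamplighter}.

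Unique ergodicity is governed by the measure $\nu$, rather than by its support.

\begin{defn}\label{defn-dominates}
Let $\nu$ and $\nu'$ be probability measures on $\Sub(G)$. We say that $\nu$ \emph{dominates} $\nu'$, and write $\nu' \preceq \nu$, if there is a probability measure on $\{(K,H) \mid K \subset H\} \subset \Sub(G)^2$ with first marginal $\nu'$ and second marginal $\nu$.
\end{defn}

Our second main theorem is the Jewett--Krieger theorem for actions with stabilizers.

\begin{thm}\label{thm-JK}
Let $G$ be a countable amenable group, and let $(Y,G,m)$ be an ergodic measure-preserving action. The following are equivalent.
\begin{enumerate}
\item The action has a uniquely ergodic model.
\item The action has a strictly ergodic zero-dimensional model.
\item The IRS $\nu$ dominates every IRS $\nu'$ with $\nu'(\Sigma) = 1$.
\end{enumerate}
\end{thm}

For a free action $\Sigma$ is a point, and the conditions of both theorems hold trivially. Our proofs do not use the free case. Condition (3) of Theorem \ref{thm-JK} holds if $\nu$ is the only IRS on $\Sigma$, for instance if almost all stabilizers are conjugate, but it can also hold when $\Sigma$ carries other IRS's. There are actions of the lamplighter group with a minimal model and no uniquely ergodic one. In Theorem \ref{thm-family} we prove a more general statement, which determines the finite lists of actions that occur as the list of all ergodic measures of a compact $G$-space.

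\medskip
The known constructions of strictly ergodic models copy typical orbit names along Rokhlin towers with F\o lner shapes. Such towers fill most of the space only if the action is essentially free \cite{Joseph2,GGGKN}. Our substitute for them applies to every zero-dimensional action of an amenable group.

A \emph{coloring} of a $G$-space $W$ is a map $c: W \to A$ to a finite set. For finite $F \subset G$, the \emph{$F$-pattern} of $c$ at $w$ is $(c(fw))_{f \in F} \in A^F$. A \emph{rule} $\cR$ consists of a finite set $F \owns e$, its \emph{window}, and a set of forbidden patterns in $A^F$. We write $\Bad_\cR(c)$, or $\Bad(c)$, for the set of points at which the pattern of $c$ is forbidden. Let $M_G(W)$ be the set of invariant Borel probability measures on $W$.

\begin{thm}\label{thm-minimax}
Let $G$ be a countable amenable group, and let $W$ be a zero-dimensional compact $G$-space. Then for every rule
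$$\inf_{c \ {\rm continuous}} \ \sup_{\lambda \in M_G(W)} \lambda(\Bad(c)) \ = \ \sup_{\lambda \in M_G(W)} \ \inf_{c \ {\rm Borel}} \lambda(\Bad(c)).$$
\end{thm}

For free and essentially free actions, this can be deduced from the tiling theorems in \cite{KS,GGGKN}. In general the stabilizers vary discontinuously, and one cannot select well separated places for local modifications in a continuous way. We make all modifications at once, and use the submodularity of the boundary functional to show that their overlaps do no harm.

\medskip
We turn to applications. Every ergodic IRS comes from an ergodic measure-preserving action, so the main theorems answer the second part of Problem \ref{prob-main}.

\begin{cor}\label{cor-realization}
Let $G$ be a countable group.
\begin{enumerate}
\item An ergodic IRS is the distribution of stabilizers for an invariant measure on a minimal compact $G$-space if and only if its support satisfies condition (2) of Theorem \ref{thm-minimal}.
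\item If $G$ is amenable, then an ergodic IRS is the distribution of stabilizers of a strictly ergodic compact $G$-space if and only if it dominates every IRS concentrated on its support.
\item A subgroup of $G$ is the stabilizer of a point in a minimal compact $G$-space if and only if the closure of its conjugacy class satisfies condition (2) of Theorem \ref{thm-minimal}.
\end{enumerate}
\end{cor}

Part (3) contains, for countable groups, the theorem of Matte Bon and Tsankov \cite{MT} and Elek \cite{Elek2018} that every URS is a stabilizer URS. For the minimal equicontinuous actions studied in \cite{GL}, the domination property in (2) holds whether or not $G$ is amenable, see Proposition \ref{prop-equicts}.

A minimal action is \emph{topologically free} if some point has trivial stabilizer, or equivalently if its stabilizer URS is the trivial one, $\{\{e\}\}$. A group is \emph{allosteric} if it has a topologically free minimal action with an ergodic invariant probability measure for which the action is not essentially free. The main question of \cite{Joseph1} is to identify these groups. Known examples include non-abelian free groups \cite{BG,AE}, non-amenable surface groups \cite{Joseph1}, and certain residually finite wreath products \cite{Joseph2,HW}. These come from profinite actions, and it is noted in \cite{Joseph2} that no example was known which is not residually finite.

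\begin{thm}\label{thm-allosteric}
A countable group is allosteric if and only if it has an IRS, other than $\delta_{\{e\}}$, whose support contains no non-trivial URS. All countable acylindrically hyperbolic groups are allosteric, and so are all wreath products $A \wr Q$ of countable groups with $A$ non-trivial and $Q$ infinite.
\end{thm}

The necessity of this condition is used in \cite{Joseph2} to show that certain groups are not allosteric. The theorem covers all non-elementary hyperbolic groups, including those with property (T), and many groups which are not residually finite.

\medskip
Section \ref{sec-prelim} collects preliminary facts, and Section \ref{sec-minimal} contains the proof of Theorem \ref{thm-minimal}. We prove Theorem \ref{thm-minimax} in Section \ref{sec-minimax}, and use it to prove Theorem \ref{thm-JK} in Section \ref{sec-JK}. Examples and applications are in Section \ref{sec-applications}.

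\section{Measures and sets of subgroups}\label{sec-prelim}

\subsection{Names and Borel graphs}
For a compact metrizable space $B$, the group $G$ acts on $B^G$ by $(gu)(k) = u(kg)$. A map $c: W \to B$ on a $G$-space has the \emph{name map}
$$\widehat c: W \to B^G, \qquad \widehat c(w) = (c(gw))_{g \in G},$$
which is equivariant. An injective Borel map between standard Borel spaces is a Borel isomorphism onto a Borel set. So an equivariant Borel map from $(Y,m)$ to a compact $G$-space, which is injective on an invariant conull set, defines a model.

We use two standard facts about a Borel graph of bounded degree \cite{KST}. It has a proper Borel coloring with finitely many colors, and every Borel set of vertices has a maximal independent subset which is Borel.

\subsection{The support of the distribution of stabilizers}

\begin{lemma}\label{lemma-support}
Conditions (2) and (3) of Theorem \ref{thm-minimal} are equivalent. If they hold, then $Z$ is the closure of the set of members of $\Sigma$ which are minimal under inclusion.
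\end{lemma}

\proof For finite $F \subset G$, the set $O_F = \{H \in \Sigma \mid H \cap F = \emptyset\}$ is clopen in $\Sigma$, and its preimage under $\St$ is $\Mov(F)$ up to a null set. Since $\Sigma$ is the support of $\nu$, condition (3) says that finitely many translates of each non-empty $O_F$ cover $\Sigma$.

Assume (2), and suppose $O_F \ne \emptyset$. Then $O_F$ meets $Z$. The complement in $\Sigma$ of the union of the translates of $O_F$ is closed and invariant, and contains no URS. So it is empty, and (3) follows by compactness.

Assume (3), and let $Z \subset \Sigma$ be any URS. Then $Z$ meets every non-empty $O_F$. Given $H \in \Sigma$, apply this to all finite $F \subset G - H$. By compactness some $K \in Z$ is contained in $H$. In particular, $Z$ contains every member of $\Sigma$ which is minimal under inclusion. Such members exist by Zorn's lemma, because a closed subset of $\Sub(G)$ contains the intersection of each of its chains. They form an invariant set, so $Z$ is the closure of this set, and $Z$ is unique.
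\endproof

\subsection{Domination}
The relation $\preceq$ is transitive, as one sees by gluing two couplings along their common marginal. If $G$ is amenable, then a continuous equivariant surjection of compact $G$-spaces $W' \to W$ induces a surjection $M_G(W') \to M_G(W)$. Indeed, the lifts of an invariant measure form a non-empty compact convex invariant set, which contains a fixed point. We refer to this as \emph{lifting} a measure.

\begin{lemma}\label{lemma-fixedpoint}
Let $X$ be a compact $G$-space. The set $\{(x,H) \in X \times \Sub(G) \mid H \subset G_x\}$ is closed and invariant. Its projection to $\Sub(G)$ contains the support of $\St_*\mu$ for every probability measure $\mu$ on $X$.
\end{lemma}

\proof Suppose $(x_n,H_n) \to (x,H)$ with $H_n \subset G_{x_n}$. Each $h \in H$ fixes $x_n$ for large $n$, and so fixes $x$. Thus the set is closed, and it is clearly invariant. Its projection is closed and contains all stabilizers.
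\endproof

The next lemma says that colorings can be transferred to an action with smaller stabilizers. The argument is familiar from the study of weak containment of hyperfinite actions, compare \cite{Elek2012}.

\begin{lemma}\label{lemma-transfer}
Let $G$ be amenable, and let $(W,G,\lambda)$ and $(Y,G,m)$ be measure-preserving actions with $\St_*\lambda \preceq \St_*m$. For every rule, every Borel coloring $c$ of $Y$ and every $\eta > 0$, there is a Borel coloring $c'$ of $W$ with $\lambda(\Bad(c')) \leq m(\Bad(c)) + \eta$.
\end{lemma}

\proof By amenability the coupling $\sigma$ in Definition \ref{defn-dominates} can be chosen invariant. Let $\lambda_K$ and $m_H$ be the disintegrations of $\lambda$ and $m$ over the stabilizer maps. Then $\rho = \int \lambda_K \times m_H \, d\sigma(K,H)$ is an invariant measure on $W \times Y$ with marginals $\lambda$ and $m$, and $G_w \subset G_y$ for $\rho$-almost every $(w,y)$. Write $\rho = \int \delta_w \times \rho_w \, d\lambda(w)$. After discarding an invariant null set from $W$, we have $\rho_{gw} = g_*\rho_w$ and $\rho_w\{y \mid G_w \subset G_y\} = 1$ for all $g$ and $w$. Put $b(w) = \rho_w(\Bad(c))$, so that $\int b \, d\lambda = m(\Bad(c))$.

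By \cite{CFW}, after discarding another null set, the orbit relation of $W$ is an increasing union of Borel equivalence relations with finite classes. Let $F$ be the window of the rule. Choose one of these relations, $R$, such that the set $I = \{w \mid Fw \subset [w]_R\}$ has measure at least $1 - \eta$.

Let $t = [w]_R$ be a class. If $G_w \subset G_y$, then $c_y(gw) = c(gy)$ is a well-defined coloring of the orbit of $w$. The point $gw$ is bad for $c_y$ exactly when $gy \in \Bad(c)$, and this has $\rho_w$-probability $b(gw)$. Averaging over $y$, we see that some coloring of $t$ has at most $\sum_{v \in t} b(v)$ bad points in $t \cap I$. Using a Borel linear order on $W$, take the lexicographically first such coloring on each class. This defines $c'$. Since $\lambda$ is $R$-invariant, we get $\lambda(I \cap \Bad(c')) \leq \int b \, d\lambda$.
\endproof

\section{Minimal models}\label{sec-minimal}

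As in \cite{Weiss2012}, we obtain minimality by copying every pattern which occurs to a syndetic set of places. A pattern seen at $y_0$ can be copied to points whose stabilizers are locally contained in $G_{y_0}$, and condition (3) of Theorem \ref{thm-minimal} provides enough such points. Later copies must not undo the earlier work, and we ensure this with the following notion, whose name is borrowed from distributed computing \cite{mending}.

In this section colorings of $Y$ are Borel, and null sets are ignored. A coloring $c$ \emph{obeys} a rule if $\Bad(c)$ is null.

\subsection{Mendable rules}

\begin{defn}
A rule $\cR$ with colors in $A$ is \emph{mendable} on $(Y,G,m)$ if there is a finite set $E \subset G$ with the following property. For every coloring $a: Y \to A$, there is a coloring which obeys $\cR$ and agrees with $a$ outside $E \cdot \Bad_\cR(a)$.
\end{defn}

Let $p \in A^L$ be a pattern, and let $K \subset G$ be finite. For a coloring $a$, let $O(a)$ be the set of points at which $a$ has the pattern $p$, and let
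$$V_K(a) = \{y \in Y \mid Ky \cap O(a) = \emptyset\}.$$
We denote by $\cR(p,K)$ the rule whose set of bad points is $\Bad_\cR(a) \cup V_K(a)$. If $a$ obeys $\cR(p,K)$, then $a$ obeys $\cR$ and $O(a)$ is syndetic.

\begin{lemma}\label{lemma-plant}
Let $(Y,G,m)$ be ergodic and satisfy condition (3) of Theorem \ref{thm-minimal}. Let $c$ be a coloring which obeys a mendable rule $\cR$, let $p \in A^L$ occur in $c$ with positive measure, and let $\e > 0$. Then there are a finite set $K \subset G$ and a coloring $c'$ such that $\cR(p,K)$ is mendable, $c'$ obeys $\cR(p,K)$, and $m(c' \ne c) < \e$.
\end{lemma}

\proof Let $P$ be a finite symmetric set which contains $L$, the window of $\cR$, and a set $E$ which witnesses that $\cR$ is mendable. Choose $y_0 \in O(c)$ such that $G_{y_0} \in \Sigma$ and the orbit of $y_0$ misses $\Bad_\cR(c)$. The set $U = \Mov(P^6 - G_{y_0})$ is the preimage of a neighborhood of $G_{y_0}$, so it has positive measure. Hence $JU = Y$ for some finite symmetric $J \owns e$. Let $K$ be any finite set containing $P^6J$. We prove the following claim.

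\medskip
\emph{If $a$ obeys $\cR$, then some coloring which obeys $\cR(p,K)$ agrees with $a$ outside $P^5 J V_K(a)$.}
\medskip

Write $V = V_K(a)$. Choose a Borel set $B \subset U \cap JV$ which is maximal subject to the sets $P^3b$, $b \in B$, being pairwise disjoint. Define
$$a_1(gb) = c(gy_0) \quad \textrm{for } g \in P^3, \ b \in B,$$
and put $a_1 = a$ outside $P^3B$. This is well defined: if $gb = g'b$ with $g,g' \in P^3$, then $g^{-1}g' \in P^6 \cap G_b \subset G_{y_0}$.

The pattern $p$ occurs in $a_1$ at every point of $B$. For $g \in P^2$, the $P$-pattern of $a_1$ at $gb$ is that of $c$ at $gy_0$. Outside $P^4B$ the $P$-patterns of $a_1$ are those of $a$. Therefore $\Bad_\cR(a_1) \subset P^4B - P^2B$. By mendability there is a coloring $a_2$ which obeys $\cR$ and differs from $a_1$ only on $P^5B - PB$. So $B \subset O(a_2)$, and $a_2 = a$ outside $P^5B \subset P^5JV$.

The set $P^6B$ is contained in $KV$, which is disjoint from $O(a)$. It follows that $O(a) \subset O(a_2)$, and so $V_K(a_2) \subset V$. If $v \in V$, then there is $u \in U \cap Jv$, and by maximality there is $b \in B \cap P^6u \subset Kv$. Thus $V_K(a_2)$ is empty, and the claim is proved.

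Now let $a$ be any coloring, and let $D = \Bad_{\cR(p,K)}(a)$. By changing $a$ on $PD$ we obtain a coloring $a'$ which obeys $\cR$, and $V_K(a') \subset K^{-1}P^2D$. The claim, applied to $a'$, shows that $\cR(p,K)$ is mendable with the set $P^5JK^{-1}P^2$.

Finally, as $K$ increases to $G$, the sets $V_K(c)$ decrease to a null set by ergodicity. The sets $P$ and $J$ do not depend on $K$, so $m(P^5JV_K(c)) < \e$ for large $K$. The claim, applied to $c$, gives $c'$.
\endproof

\subsection{Proof of Theorem \ref{thm-minimal}}
Conditions (2) and (3) are equivalent by Lemma \ref{lemma-support}. In a minimal model the set $\Mov(F)$ is open, and finitely many translates of a non-empty open set cover the space. So (1) implies (3). The set $\Sigma$ lies in the closure of the set of stabilizers of the model, so $Z$ is its stabilizer URS.

Assume (3). Fix a countable family of Borel sets which separates the points of $Y$, and list it as $Y_1,Y_2,\ldots$ with every member repeated infinitely often. Let $L_1 \subset L_2 \subset \cdots$ be finite sets with union $G$. We construct colorings $c_n: Y \to \{0,1\}^n$ and mendable rules $\cR_n$, such that $c_n$ obeys $\cR_n$. We start with the constant coloring $c_0$ and a rule $\cR_0$ which forbids nothing.

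Given $c_{n-1}$ and $\cR_{n-1}$, put $\widetilde c_n = (c_{n-1}, 1_{Y_n})$. Regard $\cR_{n-1}$ as a rule with colors in $\{0,1\}^n$ which ignores the last coordinate. It is still mendable. List the $L_n$-patterns which occur in $\widetilde c_n$ with positive measure, and apply Lemma \ref{lemma-plant} to each of them in turn. Each time take $\e$ so small that all listed patterns still occur with positive measure, which is possible by nonsingularity. We obtain $c_n$ and $\cR_n$ such that
\begin{enumerate}
\item[(a)] $m(c_n \ne \widetilde c_n) < 2^{-n}$;
\item[(b)] a coloring which obeys $\cR_n$ also obeys $\cR_{n-1}$, and has each listed pattern on a syndetic set.
\end{enumerate}

By the Borel--Cantelli lemma, every $y$ in an invariant conull set $Y'$ satisfies $c_n(y) = \widetilde c_n(y)$ for all large $n$. So there is a Borel map $c: Y' \to \{0,1\}^\mN$ such that, for each $y$ and all large $n$, the first $n$ coordinates of $c(y)$ are $c_n(y) = \widetilde c_n(y)$. In particular $c(y)_n = 1_{Y_n}(y)$ for large $n$, so $c$ is injective. Since windows are finite, (b) implies that the first $n$ coordinates of $c$ obey $\cR_n$ for every $n$.

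Let $\mu = \widehat c_* m$, and let $X \subset (\{0,1\}^\mN)^G$ be the support of $\mu$. Then $(X,\mu)$ is a zero-dimensional model. Let $C$ be a cylinder set which meets $X$, so $\mu(C) > 0$. For some $n$, the finitely many values prescribed by $C$ extend to an $L_n$-pattern which occurs in $\widetilde c_n$ with positive measure. By (b), the set $\widehat c^{\,-1}(C)$ is syndetic. So some finite union of translates of $C$ has full measure, and it contains $X$ because it is closed. This shows that $X$ is minimal. If $m$ is non-atomic, then $X$ has no isolated points, and so it is a Cantor set. \qed

\section{Continuous colorings of actions with stabilizers}\label{sec-minimax}

In this section we prove Theorem \ref{thm-minimax}. The group $G$ is amenable, and $W$ is a zero-dimensional compact $G$-space. To combine two colorings, we need a clopen set which selects the better of them for all invariant measures at once, and whose boundary costs little. This is a dynamical counterpart of the complemented partitions of unity of \cite{CETWW}.

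\subsection{Clopen sets of small cost}

\begin{prop}\label{prop-cut}
Let $h: W \to \mR$ be locally constant, let $S \subset G$ be a finite set containing $e$, and let $\eta > 0$. For a clopen set $U \subset W$ and $\lambda \in M_G(W)$, put
$$\cE_\lambda(U) = \int_W \Big( h(w) 1_U(w) + \sum_{s \in S} |1_U(sw) - 1_U(w)| \Big) \, d\lambda(w).$$
Then there is a clopen set $U$ such that
$$\cE_\lambda(U) \leq \min\Big\{0, \ \int h \, d\lambda + \eta\Big\} \quad \textrm{for all } \lambda \in M_G(W).$$
\end{prop}

\proof We define an operation $U \mapsto U'$ on clopen sets, independent of $\lambda$, which lowers all the costs $\cE_\lambda$ simultaneously. All counting takes place in $G$, not in the orbits, so stabilizers play no role.

\emph{Gains.} For $w \in W$, $I \subset G$ and $k \in G$, put
$$\ell_w(I,k) = h(kw)1_I(k) + \sum_{s \in S} |1_I(sk) - 1_I(k)|.$$
This depends on $I$ only through $I \cap Sk$, and its absolute value is at most $M = \|h\|_\infty + |S|$. Fix a clopen set $U$, and let $U_w = \{k \in G \mid kw \in U\}$. By invariance,
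\begin{align}\label{eq-localcost} \int \ell_w(U_w,k) \, d\lambda(w) = \cE_\lambda(U) \quad \textrm{for every } k \in G. \end{align}
The \emph{gain} of a finite set $Q \subset G$ is the finite sum
$$\gamma_w(Q) = \sum_{k \in G} \big( \ell_w(U_w,k) - \ell_w(U_w \cup Q,k) \big).$$
It is locally constant in $w$, and it satisfies $\gamma_w(\emptyset) = 0$ and $\gamma_w(Qg) = \gamma_{gw}(Q)$. It is additive on sets $Q,Q'$ with $S^{-1}Q \cap S^{-1}Q' = \emptyset$. The function $I \mapsto 1_I(k)$ is modular, and $I \mapsto |1_I(sk) - 1_I(k)|$ is submodular. Hence for all finite $Q$ and $Q'$
\begin{align}\label{eq-supermodular} \gamma_w(Q \cup Q') + \gamma_w(Q \cap Q') \geq \gamma_w(Q) + \gamma_w(Q'). \end{align}

\emph{The operation.} For finite $T \subset G$, let $T^- = \{k \mid Sk \subset T\}$ and $T^+ = S^{-1}T$. Choose a F\o lner set $T$, independent of $U$, such that $T^- \ne \emptyset$ and $2M|T^+ - T^-| \leq \eta |T^-|/2$. Fix an ordering of the subsets of $T$. Let $Q(w)$ be the first subset of $T$ on which $\gamma_w$ attains its maximum over such subsets, and let $\Gamma(w) \geq 0$ be this maximum. Both are locally constant in $w$, so the set
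$$U' = U \cup \bigcup_{q \in T} q \cdot \{w \in W \mid q \in Q(w)\}$$
is clopen. For a given $w$, write $Q_g = Q(gw)g \subset Tg$. Then
\begin{align}\label{eq-newname} U'_w = U_w \cup \bigcup_{g \in G} Q_g. \end{align}

If $k \in T^-$, then $\ell_w(U_w \cup T,k) = h(kw)$. The terms of $\gamma_w(T)$ with $k \notin T^+$ vanish. So \eqref{eq-localcost} gives
\begin{align}\label{eq-gainlower} \int \Gamma \, d\lambda \geq \int \gamma_w(T) \, d\lambda(w) \geq |T^-| \Big( \cE_\lambda(U) - \int h \, d\lambda - \frac{\eta}{2} \Big). \end{align}

\emph{The operation realizes a fixed part of the gain.} Let $D = |T^+|^2$. We show that
\begin{align}\label{eq-decrease} \cE_\lambda(U) - \cE_\lambda(U') \geq \frac{1}{D} \int \Gamma \, d\lambda. \end{align}
The set $Q_g$ maximizes $\gamma_w$ among the subsets of $Tg$. So by \eqref{eq-supermodular}, for every finite $R \subset G$,
\begin{align}\label{eq-noharm} \gamma_w(R \cup Q_g) \geq \gamma_w(R) + \gamma_w(Q_g) - \gamma_w(R \cap Q_g) \geq \gamma_w(R). \end{align}
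For finite $\Phi \subset G$, put $R_\Phi = \bigcup_{g \in \Phi} Q_g$. Each translate $T^+g$ meets $T^+g'$ for fewer than $D$ elements $g' \ne g$. Hence $\Phi$ splits into $D$ parts, in each of which the sets $T^+g$ are pairwise disjoint. Let $\Phi'$ be a part on which the sum of the numbers $\Gamma(gw)$ is largest. By \eqref{eq-noharm} and additivity,
$$\gamma_w(R_\Phi) \geq \gamma_w(R_{\Phi'}) = \sum_{g \in \Phi'} \Gamma(gw) \geq \frac{1}{D} \sum_{g \in \Phi} \Gamma(gw).$$

Let $\Phi^{\rm in} = \{k \mid T^{-1}Sk \subset \Phi\}$ and $\Phi^{\rm out} = S^{-1}T\Phi$. For $k \in \Phi^{\rm in}$, the sets $U_w \cup R_\Phi$ and $U'_w$ agree on $Sk$, by \eqref{eq-newname}. The terms of $\gamma_w(R_\Phi)$ with $k \notin \Phi^{\rm out}$ vanish. Integrating over $w$, and using \eqref{eq-localcost} for $U$ and $U'$, we obtain
$$|\Phi^{\rm in}| \big( \cE_\lambda(U) - \cE_\lambda(U') \big) + 2M|\Phi^{\rm out} - \Phi^{\rm in}| \geq \frac{|\Phi|}{D} \int \Gamma \, d\lambda.$$
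Divide by $|\Phi|$, and let $\Phi$ run through a left F\o lner sequence. This proves \eqref{eq-decrease}.

\emph{Iteration.} Put $U_0 = \emptyset$ and $U_{j+1} = U_j'$. By \eqref{eq-decrease}, the sequence $\cE_\lambda(U_j)$ is non-increasing, so $\cE_\lambda(U_j) \leq 0$. Let $\theta = |T^-|/D \in (0,1]$, and let $a_j$ be the positive part of $\cE_\lambda(U_j) - \int h \, d\lambda - \eta/2$. Then $a_0 \leq M$, and \eqref{eq-gainlower} and \eqref{eq-decrease} give $a_{j+1} \leq (1-\theta)a_j$. If $(1-\theta)^jM \leq \eta/2$, then $U_j$ has the required property for every $\lambda$.
\endproof

\begin{lemma}\label{lemma-patch}
Fix a rule, continuous colorings $c_0$ and $c_1$ of $W$, and numbers $\kappa \geq 0$ and $\eta > 0$. There is a continuous coloring $c$ such that for all $\lambda \in M_G(W)$
$$\lambda(\Bad(c)) + \kappa \, \lambda(c \ne c_0) \leq \min\{\lambda(\Bad(c_0)), \ \lambda(\Bad(c_1)) + \kappa + \eta\}.$$
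\end{lemma}

\proof Apply Proposition \ref{prop-cut} to the window $S$ of the rule and the function $h = 1_{\Bad(c_1)} + \kappa - 1_{\Bad(c_0)}$. Let $c = c_1$ on $U$, and $c = c_0$ elsewhere. If $Sw$ lies in $U$, or in its complement, then the pattern of $c$ at $w$ is that of $c_1$, or of $c_0$, respectively. Otherwise the sum over $S$ in the definition of $\cE_\lambda(U)$ is at least $1$ at $w$. Therefore
$$\lambda(\Bad(c)) + \kappa\,\lambda(U) \leq \lambda(\Bad(c_0)) + \cE_\lambda(U),$$
and the lemma follows.
\endproof

\subsection{Proof of Theorem \ref{thm-minimax}}
Let $\beta$ be the right-hand side. The left-hand side is clearly at least $\beta$. Let $\eta > 0$. For a fixed measure, Borel colorings can be approximated in measure by continuous ones. So for every $\lambda \in M_G(W)$ there is a continuous $c$ with $\lambda(\Bad(c)) < \beta + \eta$. This is an open condition on $\lambda$, since $\Bad(c)$ is clopen. By compactness there are continuous colorings $c_1,\ldots,c_r$ with $\min_j \lambda(\Bad(c_j)) < \beta + \eta$ for every $\lambda$. Combine them one at a time by Lemma \ref{lemma-patch}, with $\kappa = 0$ and error $\eta/r$. The result is a continuous coloring $c$ with $\lambda(\Bad(c)) < \beta + 2\eta$ for every $\lambda$. \qed

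\section{Strictly ergodic models}\label{sec-JK}

We prove Theorem \ref{thm-JK} in the following more general form.

\begin{thm}\label{thm-family}
Let $G$ be a countable amenable group, and let $(Y_i,G,m_i)$, $1 \leq i \leq k$, be ergodic measure-preserving actions. Let $\nu_i = \St_*m_i$, and let $\Sigma$ be the union of the supports of the $\nu_i$. The following are equivalent.
\begin{enumerate}
\item There is a compact $G$-space $X$ with exactly $k$ ergodic invariant probability measures $\mu_1,\ldots,\mu_k$, such that $(X,\mu_i)$ is a model of $(Y_i,G,m_i)$ for each $i$.
\item Every IRS concentrated on $\Sigma$ is dominated by a convex combination of $\nu_1,\ldots,\nu_k$.
\end{enumerate}
In this case $X$ can be chosen zero-dimensional.
\end{thm}

Assume (1), and let $\nu'$ be an IRS concentrated on $\Sigma$. By Lemma \ref{lemma-fixedpoint}, it lifts to an invariant measure on $\{(x,H) \in X \times \Sigma \mid H \subset G_x\}$. The marginal of this measure on $X$ is a convex combination $\sum t_i\mu_i$. The distribution of $(H,G_x)$ then shows that $\nu' \preceq \sum t_i\nu_i$.

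For the rest of the section we assume (2). We first place the actions in a large compact space $\Omega$ whose stabilizers are controlled by $\Sigma$. We then construct continuous equivariant maps of $\Omega$ to itself which almost fix the given actions and push all other invariant measures towards them. The space $X$ will be an inverse limit along such maps.

\subsection{The ambient space}
Let $F_1 \subset F_2 \subset \cdots$ be finite symmetric sets which contain $e$ and have union $G$. We say that a coloring $\zeta$ of a $G$-space is \emph{$n$-separating} at $w$ if the set
$$\{f \in F_n \mid \zeta(fw) = \zeta(w)\}$$
is contained in a member of $\Sigma$. This depends only on the $F_n$-pattern of $\zeta$ at $w$.

Let $Y$ be the disjoint union of the $Y_i$, with the null set of points whose stabilizers are not in $\Sigma$ removed. Choose Borel colorings $\xi_n: Y \to B_n$ such that $\xi_n(fy) \ne \xi_n(y)$ whenever $f \in F_n - G_y$. Then $\xi_n$ is $n$-separating everywhere. By refining these colorings and adding unused colors, we may assume that together they separate the points of $Y$, and that $|B_n| > |F_n|$.

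Let $B = \prod_n B_n$. For $u \in B^G$, let $\zeta_n(u)$ be the $n$-th coordinate of $u(e)$. Define
$$\Omega = \{u \in B^G \mid \zeta_n \textrm{ is $n$-separating at } gu \textrm{ for all } n \geq 1, \ g \in G\}.$$
This is a zero-dimensional compact $G$-space. The name map of $(\xi_n)_{n \geq 1}$ is an equivariant injection of $Y$ into $\Omega$. We use it to regard $m_1,\ldots,m_k$ as distinct ergodic measures on $\Omega$, and we denote their convex hull by $\cK \subset M_G(\Omega)$.

\begin{lemma}\label{lemma-omega}
For every $\lambda \in M_G(\Omega)$ there is $m \in \cK$ with $\St_*\lambda \preceq \St_*m$.
\end{lemma}

\proof Let $u \in \Omega$. For every $n$, the set $G_u \cap F_n$ is contained in some $H_n \in \Sigma$. The limit of a convergent subsequence of $(H_n)$ is a member of $\Sigma$ which contains $G_u$. So $\St_*\lambda$ lifts to an invariant measure on the compact set $\{(K,H) \in \Sub(G) \times \Sigma \mid K \subset H\}$. Thus $\St_*\lambda$ is dominated by an IRS concentrated on $\Sigma$, and the lemma follows from (2).
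\endproof

\begin{lemma}\label{lemma-repair}
Let $\zeta: \Omega \to B_n$ be continuous, and let $V$ be the clopen set of points at which it is not $n$-separating. There is a continuous coloring $\zeta': \Omega \to B_n$ which is $n$-separating everywhere and agrees with $\zeta$ outside $V$.
\end{lemma}

\proof Let $\beta = (\zeta,\zeta_n)$. Call $u$ and $fu$ neighbors if $f \in F_n$ and $\beta(fu) \ne \beta(u)$. This relation is symmetric, and each point has fewer than $|B_n|$ neighbors. Starting from $\zeta$, go through the finitely many fibers of $\beta$ in turn. Give each point of $V$ in the current fiber the first color which none of its neighbors has at that moment. Each step preserves continuity. Points of one fiber are never neighbors, so in the final coloring $\zeta'$ every point of $V$ differs from all its neighbors.

Suppose $\zeta'(fu) = \zeta'(u)$ with $f \in F_n$. If $u \in V$, then $u$ and $fu$ are not neighbors, so $\zeta_n(fu) = \zeta_n(u)$. Since $\zeta_n$ is $n$-separating at $u$, so is $\zeta'$. If $u \notin V$, then either $fu \notin V$, or $fu \in V$ and the two points are not neighbors. In both cases $\zeta(fu) = \zeta(u)$. Since $\zeta$ is $n$-separating at $u$, so is $\zeta'$.
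\endproof

\subsection{Maps which contract the set of invariant measures}
Fix compatible metrics $d$ on $\Omega$ and $d_*$ on $M_G(\Omega)$.

\begin{prop}\label{prop-contract}
There are continuous equivariant maps $\psi_n: \Omega \to \Omega$, $n \geq 1$, which converge to the identity in measure with respect to each $m_i$, and satisfy
$$\lim_{n \to \infty} \ \sup_{\lambda \in M_G(\Omega)} d_*((\psi_n)_*\lambda, \cK) = 0.$$
\end{prop}

\proof Fix $n$, and let $\kappa = 1/(n|F_n|)$, $A = B_1 \times \cdots \times B_n$ and $c_0 = (\zeta_1,\ldots,\zeta_n)$. For a coloring $c: \Omega \to A$, let $p(c,\lambda)$ be the distribution of its $F_n$-pattern under $\lambda$. For a finite set $\Phi \subset G$, let $p_\Phi(c,u)$ be the empirical distribution of its $F_n$-patterns at the points $gu$, $g \in \Phi$, counted with multiplicity. For invariant $\lambda$ we have
\begin{align}\label{eq-empirical} p(c,\lambda) = \int p_\Phi(c,u) \, d\lambda(u). \end{align}
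We compare distributions in the $\ell^1$ norm. Let $\cP$ be the convex set $\{p(c_0,m) \mid m \in \cK\}$.

By the mean ergodic theorem we can choose $\Phi$ such that, for each $i$, the distribution $p_\Phi(c_0,u)$ is within $\kappa$ of $p(c_0,m_i)$ outside a set of $m_i$-measure less than $\kappa^2$. Consider the rule for which $u \in \Bad(c)$ if
\begin{itemize}
\item the distance from $p_\Phi(c,u)$ to $\cP$ is greater than $\kappa$, or
\item for some $j \leq n$, the $j$-th coordinate of $c$ is not $j$-separating at $u$.
\end{itemize}
Then $\max_{m \in \cK} m(\Bad(c_0)) < \kappa^2$. By Lemmas \ref{lemma-omega} and \ref{lemma-transfer}, the right-hand side in Theorem \ref{thm-minimax} is at most this maximum. So there is a continuous coloring $c_1$ with $\lambda(\Bad(c_1)) < \kappa^2$ for all $\lambda \in M_G(\Omega)$.

Apply Lemma \ref{lemma-patch} to $c_0$ and $c_1$, with $\eta = \kappa$. The two terms of the minimum show that the resulting coloring $c_2$ satisfies
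$$m_i(c_2 \ne c_0) < \kappa \ \textrm{ for all } i, \qquad \lambda(\Bad(c_2)) \leq 3\kappa \ \textrm{ for all } \lambda \in M_G(\Omega).$$
By \eqref{eq-empirical} and convexity, $p(c_2,\lambda)$ is within $7\kappa$ of $\cP$.

Now apply Lemma \ref{lemma-repair} to each coordinate of $c_2$. We obtain a continuous coloring $c$ which agrees with $c_2$ outside $\Bad(c_2)$, and whose $j$-th coordinate is $j$-separating everywhere, for each $j \leq n$. Then $m_i(c \ne c_0) < 4\kappa$. Also, for every $\lambda \in M_G(\Omega)$, the distance from $p(c,\lambda)$ to $\cP$ is at most $7\kappa + 6|F_n|\kappa \leq 13/n$.

Let $\psi_n$ be the name map of $(c,\zeta_{n+1},\zeta_{n+2},\ldots): \Omega \to B$. It is continuous and equivariant, and takes values in $\Omega$. It changes any given coordinate with $m_i$-probability less than $4/n$, so $\psi_n$ tends to the identity in measure. For every $\lambda$ there is $m \in \cK$ such that $(\psi_n)_*\lambda$ and $m$ have marginals on $(B_1 \times \cdots \times B_n)^{F_n}$ within $13/n$ of each other. This gives the last assertion.
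\endproof

\subsection{Proof of Theorems \ref{thm-family} and \ref{thm-JK}}
The remaining step is a measurable variant of Brown's approximation argument for inverse limits \cite{Brown}. We choose maps $\phi_1,\phi_2,\ldots$ inductively from the sequence in Proposition \ref{prop-contract}. For $n \leq N$, write $\phi_{n,N} = \phi_n \circ \cdots \circ \phi_{N-1}$, with $\phi_{N,N} = id$.

Suppose $\phi_1,\ldots,\phi_{N-1}$ are chosen. The maps $\phi_{n,N}$, and the maps they induce on $M_G(\Omega)$, are uniformly continuous. So we can choose $\phi_N$ such that
\begin{enumerate}
\item[(a)] $\int d(\phi_{n,N+1}(u),\phi_{n,N}(u)) \, dm_i(u) < 2^{-N}$ for all $n \leq N$ and all $i$;
\item[(b)] for every $\lambda \in M_G(\Omega)$ there is $m \in \cK$ such that, for all $n \leq N$,
$$d_*((\phi_{n,N+1})_*\lambda, (\phi_{n,N})_*m) < 2^{-N}.$$
\end{enumerate}
Let
$$X = \{(u_n)_{n \geq 1} \in \Omega^\mN \mid u_n = \phi_n(u_{n+1}) \textrm{ for all } n\},$$
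with the diagonal action. This is a zero-dimensional compact $G$-space.

By (a), the limit $\pi_n(u) = \lim_N \phi_{n,N}(u)$ exists for $m_i$-almost every $u$, and
$$\int d(\pi_n(u),u) \, dm_i(u) \leq 2^{1-n}.$$
So the invariant Borel set $\Omega'$ on which all these limits exist and $\pi_n(u) \to u$ is conull for each $m_i$. On $\Omega'$ the maps $\pi_n$ are equivariant, and $\pi_n = \phi_n \circ \pi_{n+1}$. They define an equivariant map $\pi: \Omega' \to X$, which is injective because $u = \lim_n \pi_n(u)$. Therefore the measures $\mu_i = \pi_*m_i$ are distinct and ergodic, and $(X,\mu_i)$ is a model of $(Y_i,G,m_i)$.

Let $\lambda \in M_G(X)$, and let $\lambda_n$ be its marginal on the $n$-th copy of $\Omega$. Then $\lambda_n = (\phi_{n,N+1})_*\lambda_{N+1}$. By (b), for every $N$ there is a probability vector $t^N \in \mR^k$ such that
$$d_*\Big(\lambda_n, \ \sum_i t_i^N (\phi_{n,N})_*m_i\Big) < 2^{-N} \quad \textrm{for all } n \leq N.$$
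Let $N \to \infty$ along a subsequence for which $t^N$ converges to some $t$. We get $\lambda_n = \sum_i t_i(\pi_n)_*m_i$ for every $n$. A measure on an inverse limit is determined by its marginals, so $\lambda = \sum_i t_i\mu_i$. This proves Theorem \ref{thm-family}.

For $k=1$, we obtain that conditions (1) and (3) of Theorem \ref{thm-JK} are equivalent, and that they give a uniquely ergodic zero-dimensional model $(X,\mu)$. By amenability every non-empty closed invariant subset of $X$ carries an invariant measure, which must be $\mu$. So the support of $\mu$ is a strictly ergodic model. This proves Theorem \ref{thm-JK}. \qed

\section{Applications}\label{sec-applications}

\subsection{Proof of Corollary \ref{cor-realization}, and examples}
Every ergodic IRS is the distribution of stabilizers of an ergodic measure-preserving action \cite[Section 3.3]{CP}. Conversely, if an invariant measure has an ergodic IRS, then almost all of its ergodic components have the same IRS. So parts (1) and (2) follow from Theorems \ref{thm-minimal} and \ref{thm-JK}.

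For (3), give $G/H$ a probability measure which is positive on every point. This is an ergodic nonsingular action, and $\Sigma$ is the closure of the conjugacy class of $H$. A compact $G$-space carries a model of this action exactly when it has a point with stabilizer $H$. So Theorem \ref{thm-minimal} applies. \qed

\begin{ex}\label{ex-lamplighter}
{\rm
Let $G = (\mZ/2\mZ) \wr \mZ$. As in \cite{GW}, identify a sequence $a \in \{0,1\}^\mZ$ with the subgroup generated by the lamps at the positions $n$ with $a_n = 1$. Conjugation becomes the shift, and inclusion becomes the coordinatewise order. So every ergodic shift-invariant measure $\nu$ is an ergodic IRS. Consider any ergodic measure-preserving action with this IRS.

(a) If $\nu$ is a Bernoulli measure with full support, then $\Sigma$ contains many URS's, and there is no minimal model. This is the example of \cite{GW}.

(b) Take a minimal subshift with two ergodic measures for which the symbol $1$ has different frequencies \cite{Oxtoby}. Let $\nu$ be the one with the smaller frequency. Then $\Sigma$ is a URS, and $\nu$ does not dominate the other measure. The action has a minimal model, but no uniquely ergodic model.

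(c) Let $C \subset \mR/\mZ$ be closed, nowhere dense and of positive measure, and let $\alpha$ be irrational. Let $\nu$ be the image of Lebesgue measure under $x \mapsto a(x) = (1_C(x+n\alpha))_{n \in \mZ}$. The set $\{(x,a) \mid a \in \Sigma, \ a \leq a(x)\}$ is closed and projects onto $\Sigma$. Lifting measures to this set shows that $\nu$ dominates every IRS on $\Sigma$. Since $C$ is nowhere dense, $\Sigma$ contains the trivial subgroup. So the action is not essentially free, but it has a topologically free strictly ergodic model.

(d) Exchange the symbols $0$ and $1$ in (c). Then $\Sigma$ still contains exactly one URS, which now consists of the full group of lamps. The other members of $\Sigma$ do not contain this group, so there is no minimal model.
}
\end{ex}

\subsection{Proof of Theorem \ref{thm-allosteric}}
If $G$ is allosteric, then by Theorem \ref{thm-minimal} the IRS of an action which witnesses this has the stated property. Conversely, suppose an IRS has this property. Then so does one of its ergodic components. The support of this component satisfies condition (2) of Theorem \ref{thm-minimal}, with $Z$ trivial. A minimal model of an ergodic action with this IRS is topologically free and not essentially free. This proves the first statement.

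For the second statement we use the following lemma. As in the profinite constructions of \cite{BG,Joseph1,Joseph2}, the idea is to kill a large family of conjugate subgroups while leaving gaps of every size.

\begin{lemma}\label{lemma-allosteric}
Let $N$ be a normal subgroup of $G$ with infinite quotient $Q$, let $D \subset Q$ be a finite subgroup, and let $I = Q/D$. Suppose that $N$ is the free product, or the direct sum, of non-trivial subgroups $N_i$, $i \in I$, and that $gN_ig^{-1}$ is conjugate in $N$ to $N_{gi}$ for all $g \in G$ and $i \in I$. Then $G$ is allosteric.
\end{lemma}

\proof Take a free measure-preserving action $(Y,Q,m)$. If $T \subset Q$ is finite and non-empty, then a maximal Borel set whose translates by $T$ are pairwise disjoint is syndetic and has measure at most $1/|T|$. Let $P_1 \subset P_2 \subset \cdots$ be finite sets with union $Q$ and $DP_n = P_n$. Choose syndetic sets $B_n \subset Y$ with $m(P_nB_n) \leq 2^{-n-1}$. Then $C = Y - \bigcup_n P_nB_n$ is $D$-invariant, and $m(C) \geq 1/2$. Put
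$$I(y) = \{qD \in I \mid q^{-1}y \in C\},$$
and let $H(y)$ be the normal closure in $N$ of the groups $N_i$, $i \in I(y)$. Equivalently, $H(y)$ is the kernel of the retraction of $N$ onto the subgroup generated by the other factors. The map $y \mapsto H(y)$ is Borel and $G$-equivariant, so its distribution is an IRS. It is not $\delta_{\{e\}}$, since $H(y)$ is non-trivial for $y \in C$.

Let $F \subset G - \{e\}$ be finite. Then $F \cap N$ lies in the subgroup generated by the factors $N_i$ with $i$ in a finite set $I_0$. If $n$ is large and $y \in B_n$, then $I(y) \cap I_0 = \emptyset$, and so $H(y) \cap F = \emptyset$. Since $B_n$ is syndetic, finitely many translates of the clopen set $\{H \mid H \cap F = \emptyset\}$ cover the support of the IRS. Every URS in the support therefore meets each of these clopen sets, and so contains $\{e\}$. The first statement of Theorem \ref{thm-allosteric} now applies.
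\endproof

For a wreath product $A \wr Q$, the lemma applies with $N = \bigoplus_Q A$ and $D$ trivial.

Let $G$ be acylindrically hyperbolic. By \cite{Osin} and \cite[Section 6]{DGO}, it has infinite virtually cyclic subgroups $E$ and $E'$ such that both $\{E\}$ and $\{E,E'\}$ are hyperbolically embedded in $G$. We use two results on Dehn filling. Let $N_0$ be a normal subgroup of $E$ which avoids a certain finite subset of $E - \{e\}$, and let $N$ be its normal closure in $G$. Then $E'$ embeds in $G/N$ \cite[Theorem 7.19]{DGO}. Moreover, $N$ is the free product of the groups $tN_0t^{-1}$, where $t$ runs over a suitable left transversal of $EN$ in $G$ \cite{Sun}.

Since $E$ is residually finite, we can choose $N_0$ of finite index in $E$. Then $Q = G/N$ is infinite, the image $D$ of $E$ in $Q$ is finite, and the free factors are indexed by $G/EN = Q/D$. If $t,t'$ are in the transversal and $gt \in t'EN = Nt'E$, then $gtN_0t^{-1}g^{-1}$ is conjugate in $N$ to $t'N_0t'^{-1}$. So $G$ is allosteric by Lemma \ref{lemma-allosteric}. \qed

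\subsection{Equicontinuous actions}
Gr\"oger and Lukina \cite{GL} asked for the properties of the IRS of a minimal equicontinuous Cantor action whose stabilizer map is discontinuous on a set of positive measure. The conditions of both main theorems hold for every such action, for any acting group.

\begin{prop}\label{prop-equicts}
Let a countable group $G$ act minimally and equicontinuously on a Cantor set $X$, with invariant probability measure $\mu$. Let $\nu = \St_*\mu$, and let $\Sigma$ be its support. Then the stabilizer URS of $X$ is the closure of the set of members of $\Sigma$ which are minimal under inclusion, and $\nu$ dominates every IRS concentrated on $\Sigma$.
\end{prop}

\proof The first assertion follows from Theorem \ref{thm-minimal} and Lemma \ref{lemma-support}. For the second, identify $X$ with the boundary of a locally finite rooted tree on which $G$ acts by automorphisms, and recall that the action is uniquely ergodic \cite[Sections 2 and 3]{GL}.

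By Lemma \ref{lemma-fixedpoint}, every $H \in \Sigma$ has a non-empty closed set of fixed points. This set is the boundary of a subtree $T_H$ in which every vertex has a child. Let $\theta_H$ be the distribution of the path in $T_H$ which starts at the root and moves at each step to a uniformly chosen child. For each vertex, the set of $H$ for which it belongs to $T_H$ is closed, by Lemma \ref{lemma-fixedpoint}. So $H \mapsto \theta_H$ is Borel, and it is clearly equivariant.

Let $\nu'$ be an IRS concentrated on $\Sigma$. Choose $H$ according to $\nu'$, and then $x$ according to $\theta_H$. The distribution of $x$ is invariant, so it is $\mu$. Since $H \subset G_x$, we conclude that $\nu' \preceq \nu$.
\endproof

\end{document}
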